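\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bry}{\mathrm{Bry}}

\begin{document}
\title[Expanding Ricci solitons via surgery]{Topology of expanding gradient Ricci solitons via surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which compact manifolds with boundary, of dimension $m\ge3$, $m\ne4$, carry on their interior a complete expanding gradient Ricci soliton with scalar curvature $S>(m-1)\lambda$. The only obstruction is that the boundary must be connected and carry the fundamental group. When it vanishes, there are asymptotically conical solitons with $S>-\delta$ for every $\delta>0$. One can achieve $S>0$ whenever the manifold is built from handles of codimension at least three. Both facts follow from a surgery theorem for expanding solitons.
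\end{abstract}
\maketitle

\section{Introduction and main results}

An \emph{expander} is a complete Riemannian manifold $(M^m,g)$ with a function $f$ such that $\Ric+\Hess f=\lambda g$ for a constant $\lambda<0$. We normalize $\lambda=-1/2$. The scalar curvature $S$ always satisfies $S\ge m\lambda$. Expanders generate self-similar Ricci flows, and those asymptotic to a cone model the way the flow leaves a conical singularity.

A better lower bound on $S$ restricts the topology. Munteanu and Wang \cite[Theorem 1.4]{MW} proved that an expander with $S\ge(m-1)\lambda$ is connected at infinity, unless it is the product of a line and a compact Einstein manifold, in which case $S\equiv(m-1)\lambda$. Rimoldi and Veronelli \cite{RV} used $f$-harmonic maps to constrain the fundamental groups of compact domains in expanders with $S>(m-1)\lambda$. The question behind these results is which manifolds carry such solitons.

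The known constructions rest on symmetry \cite{Br,DW,NW}, on positive curvature \cite{SS,De1}, on K\"ahler geometry \cite{FIK,CD}, or on a degree theory in dimension four \cite{BC,BCC}. They give Euclidean spaces, special vector bundles and resolutions of cones, but they do not allow one to prescribe the topology. Here we show that the topology can be prescribed.

Let $X$ be a compact manifold, each component of which has non-empty boundary. A \emph{conical triple} on $X$ consists of a metric $g$ and a vector field $W$ on the interior $M$, such that on a collar $(r_0,\infty)\times\partial X$
\begin{equation}\label{cone}
|\nabla^j(g-dr^2-r^2\gamma)|=O(r^{-2-j}),\qquad
|\nabla^j(W+\tfrac12r\partial_r)|=O(r^{-1-j})
\end{equation}
for all $j\geq0$. We call $(\partial X,\gamma)$ the \emph{link}. If $W=\nabla f$ and $(M,g,f)$ is an expander, we speak of a \emph{conical expander}. It is never Einstein.

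\begin{thm}\label{A}
Let $X$ be a compact connected manifold with non-empty boundary, of dimension $m=3$ or $m\ge5$. The following are equivalent.
\begin{itemize}
\item[(a)] The interior of $X$ carries an expander with $S>(m-1)\lambda$.
\item[(b)] $\partial X$ is connected and $\pi_1(\partial X)\to\pi_1(X)$ is surjective.
\item[(c)] For every $\delta>0$, $X$ carries a conical expander with $S>-\delta$.
\end{itemize}
\end{thm}

Thus the hypothesis of \cite{RV} and the far stronger condition (c) single out the same manifolds. The existence part has a version in all dimensions, and a counterpart for positive scalar curvature.

\begin{thm}\label{B}
Let $X$ be a compact manifold of dimension $m\ge3$ with a handle decomposition.
\begin{itemize}
\item[(\textbf I)] If all indices are at most $m-3$, then $X$ carries a conical expander with $S>0$.
\item[(\textbf{II})] If all indices are at most $m-2$, then for every $\delta>0$ it carries a conical expander with $S>-\delta$.
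\end{itemize}
\end{thm}

\begin{remark}
Both bounds on the index are sharp. For (\textbf{II}) this follows from Theorem \ref{A}. For (\textbf I), the link of a conical expander with $S\ge0$ has positive scalar curvature, which rules out $T^{m-2}\times D^2$. In dimension four, (c)$\Rightarrow$(a)$\Rightarrow$(b) still holds. We obtain (c) there only for manifolds without $3$- and $4$-handles.
\end{remark}

Let $\Delta_f=\Delta-\nabla_{\nabla f}$, and let $\mathring R$ be the action of the curvature on symmetric $2$-tensors, with $\mathring Rg=\Ric$. A conical expander is \emph{nondegenerate} if no nonzero tensor in the kernel of $\Delta_f+2\mathring R$ tends to zero at infinity. Theorem \ref{B} comes from the following analogue of the surgery theorem of Gromov and Lawson \cite{GL}.

\begin{thm}\label{C}
Let $(g,f)$ be a nondegenerate conical expander on $X^m$. Let $X'$ be obtained from $X$ by attaching a handle of index $q$, $1\le q\le m-2$. Then $X'$ carries nondegenerate conical expanders $(g_i,f_i)$ which converge smoothly to $(g,f)$ on compact subsets of the interior of $X$, and
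\[
\liminf_{i\to\infty}\ \inf S_{g_i}\ \ge\ \inf S_g .
\]
If $q\le m-3$ and the asymptotic cone of $g$ has positive scalar curvature, then so do the $g_i$ and their asymptotic cones.
\end{thm}

\begin{coro}\label{D}
Let $\delta>0$.
\begin{itemize}
\item[(i)] Every closed connected oriented manifold of dimension at least three that bounds an oriented manifold is the link of a conical expander with $S>-\delta$. This includes all oriented $3$-manifolds.
\item[(ii)] Let $Y$ be closed and simply connected, $\dim Y\ge5$. Suppose that $Y$ bounds a spin manifold, or that $Y$ is not spin and bounds an oriented manifold. Then $Y$ is the link of a conical expander with $S>0$.
\item[(iii)] Every finitely presented group is the fundamental group of a conical expander with $S>-\delta$ in each dimension $m\ge4$, and of one with $S>0$ in each dimension $m\ge5$.
\item[(iv)] A connected open $m$-manifold with an exhausting Morse function whose indices are at most $m-2$ carries an expander with $S>-\delta$, provided $m\geq3$. If the indices are at most $m-3$, it carries one with $S>0$. In particular such expanders can have infinite topological type.
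\end{itemize}
\end{coro}

The idea of the construction is as follows. Put $k=m-q$. Surgery on the link creates a long thin neck $D^q\times S^{k-1}$. The Ricci flow out of the new cone consumes the neck from the vertex outwards. The moving front looks like $\R^q$ times a steady soliton: Bryant's if $k\ge3$, and the cigar if $k=2$. At time one this front is the core of the handle. Its curvature is unbounded as $i\to\infty$, and the main difficulty is to control its position.

Several ingredients come from earlier work. The shape of the link is that of \cite{GL}. Bryant caps emerging from pinched metrics appear in \cite{ACK,Ca}, and cigar fronts in \cite{DP}. The use of powers of $S$ as weights follows Bamler and Kleiner \cite{BK}, who build on Anderson and Chow \cite{AC}. For Poincar\'e--Einstein metrics, handles of index one were attached at infinity by Mazzeo and Pacard \cite{MP}.

Section \ref{s2} perturbs approximate solitons to exact ones, and Section \ref{s3} contains the vanishing results that this requires. Theorem \ref{C} is proved for $k\ge3$ in Section \ref{s4}. Section \ref{s5} gives the changes needed for $k=2$. The topological consequences are drawn in Section \ref{s6}.

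\section{Existence of solitons near approximate ones}\label{s2}

The \emph{error} of a conical triple is $E=2\Ric+\Lie_Wg+g$. Let $t\partial_t\phi_t=W\circ\phi_t$ and $\phi_1=\mathrm{id}$. The \emph{flow} of the triple is $g(t)=t\phi_t^*g$, $t>0$. It satisfies $\partial_tg+2\Ric=\phi_t^*E$.

We shall build triples from self-similar spacetimes. Such a spacetime has a time function $t$, a metric on each time slice and a \emph{time field} $\partial$ with $\partial t=1$. It also has a group of dilations, with generator $Z$, such that $Zt=t$, $\Lie_Zg=g$ and $[Z,t\partial]=0$. The slice $t=1$ with $W=\partial-Z$ is then a triple, with $E=\Lie_\partial g+2\Ric$. Its flow is the one seen along the trajectories of $\partial$.

Let $\Delta_L$ be the Lichnerowicz Laplacian, and put
\[
Lh=\Delta_Lh-\Lie_Wh-h,\qquad \Delta_W=\Delta-\nabla_W .
\]
Then $h(t)=t\phi_t^*h$ solves $(\partial_t-\Delta_L)h(t)=-\phi_t^*(Lh)$. On an expander $L=\Delta_f+2\mathring R$. If $\mu$ is the largest eigenvalue of $\mathring R$, Kato's inequality gives
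\begin{equation}\label{kato}
\Delta_W|h|+(2\mu+|E|)|h|\ge-|Lh|.
\end{equation}
Here $\mu$ and $|E|$ are $O(r^{-2})$, while $\Delta_Wr^{-1}=-\frac12r^{-1}+O(r^{-3})$. So $r^{-1}$ and $1+r^{-1}$ are strict supersolutions of \eqref{kato} near infinity. In particular,
\begin{equation}\label{decay}
Lh=0\ \text{ and }\ h\to0\text{ at infinity}\quad\Longrightarrow\quad |h|=O(r^{-1}).
\end{equation}
Finally, let $V(h)^c=(g+h)^{ab}\big(\Gamma(g+h)^c_{ab}-\Gamma(g)^c_{ab}\big)$ be DeTurck's vector field. The triple $(g+h,W-V(h))$ has error
\begin{equation}\label{dT}
E-Lh+Q(h),\qquad Q(h)=h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h .
\end{equation}
The coefficients in $Q$ depend smoothly on $h$ and do not involve $W$.

\begin{lemma}\label{grad}
A conical triple with $E=0$ is a conical expander, with potential $f=-(S+|W|^2)$.
\end{lemma}

\begin{proof}
Let $Y=W-\nabla f$ and $\omega=dW^\flat=dY^\flat$, so that $2\nabla_iW_j=\omega_{ij}-g_{ij}-2R_{ij}$. Taking the divergence, and contracting with $W$, gives
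\[
\nabla_j\omega_{ij}=2R_{ij}W_j-\nabla_iS,\qquad
\nabla_i|W|^2=\omega_{ij}W_j-W_i-2R_{ij}W_j .
\]
Hence
\begin{equation}\label{proca}
\nabla_j\omega_{ij}-\omega_{ij}W_j=-Y_i .
\end{equation}
The exterior derivative of this is $dd^*\omega+\Lie_W\omega+\omega=0$. By \eqref{cone} and the Weitzenb\"ock formula, $\omega=O(r^{-2})$ and $\Delta_W|\omega|\ge-Cr^{-2}|\omega|$ near infinity. Both $e^{-r^2/5}$ and $r^{-1}$ are supersolutions there. Comparing with $Ce^{-r^2/5}+cr^{-1}$ and letting $c\to0$, we get $|\omega|\le Ce^{-r^2/5}$. As $\nabla^2\omega$ is bounded, interpolation and \eqref{proca} give $|Y|\le Ce^{-r^2/11}$.

Since $\omega(Y,Y)=0$, equation \eqref{proca} implies
\[
\nabla_j(e^{-f}Y_i\omega_{ij})=-e^{-f}\big(|Y|^2+\tfrac12\omega_{ij}\omega_{ij}\big).
\]
We have $-f=r^2/4+O(1)$ and $\frac15+\frac1{11}>\frac14$. Integration therefore gives $Y=0$.
\end{proof}

The next fact is known, see \cite{Ch,BC}. We include a short proof.

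\begin{lemma}\label{pos}
A conical expander of dimension $m\ge3$ whose cone has positive scalar curvature has $S>0$.
\end{lemma}

\begin{proof}
The function $\varphi=\max(-S,0)$ has compact support. From $\Delta_fS=-S-2|\Ric|^2$ we get $\varphi\le m/2$ and
\[
\int|\nabla\varphi|^2e^{-f}\le\int\varphi^2(1-\tfrac2m\varphi)e^{-f}.
\]
On the other hand $\Delta_fe^f=-(S+\frac m2)e^f$. As in \cite{MW}, this gives
\[
\int|\nabla\varphi|^2e^{-f}\ge\int(S+\tfrac m2)\varphi^2e^{-f}=\tfrac m2\int\varphi^2(1-\tfrac2m\varphi)e^{-f}.
\]
So $\varphi$ takes only the values $0$ and $m/2$, and hence vanishes. The strong maximum principle gives $S>0$.
\end{proof}

We now equip a triple with a scale $0<\varrho\le1$ and a weight $\psi>0$. They are extended to the flow so that $\varrho/\sqrt t$ and $\psi$ are dilation invariant. For a point $P$, rescale $g(t)$ and $h(t)$ parabolically by $\varrho(P)^{-2}$. Take the parabolic $C^{j,1/2}$ norm of $h$ on $B(P,\varrho(P))\times[1-\frac12\varrho(P)^2,1]$ and divide it by $\psi(P)$. The supremum over $P$ is denoted by $\|h\|_j$. We also fix $\chi=\varrho^2$ or $\chi=1$, and define $\|\cdot\|_j'$ in the same way with $\psi/\chi$ in place of $\psi$.

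\begin{definition}
A sequence of conical triples, with such data, is \emph{admissible} if the following hold.
\begin{itemize}
\item[(H1)] We have $\chi\psi\le C\varrho^2$. On $B(P,2\varrho(P))\times[1-\frac34\varrho(P)^2,1]$ the functions $\varrho,\psi$ are uniformly comparable to their values at $P$. The rescaled flows have there uniform bounds on the injectivity radius and on all derivatives of $\Rm$ and $\partial_tg$. Near infinity $\varrho\asymp1$ and $\psi\asymp r^{-1}$; only these last constants may depend on the triple.
\item[(H2)] $\|E_i\|_j'\to0$ for every $j$.
\item[(H3)] If $\|h_i\|_2\le1$ and $\|Lh_i\|_0'\to0$ along a subsequence, then $\sup|h_i|/\psi_i\to0$ along it.
\end{itemize}
\end{definition}

\begin{proposition}\label{pert}
Given an admissible sequence, for large $i$ there are tensors $h_i$, with $\|h_i\|_j\to0$ for every $j$, such that $(g_i+h_i,W_i-V(h_i))$ is a nondegenerate conical expander with the same link. The tensor $h_i$ inherits the symmetries of the data.
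\end{proposition}

\begin{proof}
\textbf{Step a.} By (H1) and the parabolic Schauder estimates,
\[
\|h\|_{j+2}\le C_j(\sup|h|/\psi+\|Lh\|'_j).
\]
With (H3) this gives $\|h\|_2\le C\|Lh\|'_0$ for large $i$.

For fixed $i$, take a positive function equal to $r^{-1}$ near infinity. It is a strict supersolution of $\Delta_W+2\mu+|E|-\zeta$ if $\zeta\geq0$ has compact support and is large on a large set. Solving Dirichlet problems on an exhaustion and using \eqref{kato}, we see that $L-\zeta$ is an isomorphism between our spaces. Multiplication by $\zeta$ is compact, so $L$ has index zero. Hence $L$ has a uniformly bounded inverse.

\textbf{Step b.} Because $\chi\psi\le C\varrho^2$, small $h,h'$ satisfy
\[
\|Q(h)-Q(h')\|'_0\le C(\|h\|_2+\|h'\|_2)\|h-h'\|_2 .
\]
By (H2), the map $h\mapsto L^{-1}(E+Q(h))$ has a unique small fixed point $h_i$. It annihilates \eqref{dT}, and $\|h_i\|_j\to0$ by bootstrapping. For the same reason the operator $L$ of the new triple differs from the old one by $o(1)$ in norm. So it is injective, and \eqref{decay} gives nondegeneracy.

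\textbf{Step c.} It remains to verify \eqref{cone}, for fixed $i$, and to apply Lemma \ref{grad}. Transport the data to the annulus $\frac12<r<2$ of the cone by the dilations $r\mapsto r/\sqrt t$. Then \eqref{dT} becomes a quasilinear parabolic system for $h(t)$ with scalar principal part. By \eqref{cone}, its coefficients and its source have bounded spatial derivatives of all orders as $t\to0$. Moreover $|h(t)|\le C\sqrt t$ and $|\nabla h(t)|\le C$.

We apply the local $W^{2,1}_p$ estimates with zero initial data, and differentiate repeatedly in space. This bounds every $\nabla^jh(t)$ up to $t=0$. The equation then bounds $\partial_t\nabla^jh$, so $\nabla^jh(t)=O(t)$. On $M$ this means $|\nabla^jh|=O(r^{-2-j})$.
\end{proof}

\section{Vanishing results}\label{s3}

We recall the rotationally symmetric solitons on $\R^k$; see \cite{Br,Cho,De1,De2}, and \cite{BM} for $k=2$. The letter $A$ denotes the radius of the orbits.

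For $k\ge3$, Bryant's steady soliton $\Bry$ has positive curvature. We normalize it by $\Ric=\Hess u$ and $S+|\nabla u|^2=1$. At infinity, $A^2|\nabla A|^2$ has a differentiable asymptotic expansion in powers of $A^{-2}$, with positive constant term \cite{Br,ACK}.

For $k\ge2$ and $\alpha\in(0,1]$ there is a unique $O(k)$-invariant conical expander $G_\alpha$ with non-negative curvature and cone $\alpha^{-2}dA^2+A^2g_{S^{k-1}}$. The expander $G_1$ is flat and the others are positively curved. Every invariant conical expander on $\R^k$ that is positively curved at the origin is one of them. With $A$ as radial coordinate, the family is continuous in $C^\infty_{\rm loc}$, and the constants in \eqref{cone} are locally uniform in $\alpha$.

On the product of one of these metrics with a Euclidean space we have
\begin{equation}\label{AC}
\mu S\le|\Ric|^2 .
\end{equation}
Indeed, at a non-flat point $g$ lies, up to the kernel of $\mathring R$, in the sum of two eigenspaces, with eigenvalues $\mu>0>\mu_-$, and $\mathring R$ has no other positive eigenvalue. Writing $g=g_++g_-$ gives $S\le\mu|g_+|^2$ and $|\Ric|^2\ge\mu^2|g_+|^2$. The inequality also holds on round cylinders. On all these flows, therefore,
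\[
(\partial_t-\Delta-2\mu)S\ge0\ge(\partial_t-\Delta-2\mu)|h|
\qquad\text{if }\ \partial_th=\Delta_Lh .
\]

\begin{proposition}\label{van}
A solution of $\partial_th=\Delta_Lh$ vanishes in each of the following cases.
\begin{itemize}
\item[(i)] The flow is the ancient flow of $\Bry\times\R^q$ or of $S^{k-1}\times\R^{q+1}$, $k\ge3$, and $|h|\le CS^{3/2}$.
\item[(ii)] The flow is complete with bounded curvature on $(0,1]$, and $|h|\le C\sqrt t$.
\item[(iii)] The flow is that of $G_\alpha\times\R^q$ on $(0,1]$, and $|h|\le C(1+A^2/t)^{-1/2}$.
\item[(iv)] The flow is that of a nondegenerate conical expander, $h$ is self-similar, and $|h|\le C(1+A^2)^{-1/2}$ on the end at $t=1$. Here $A=r\operatorname{dist}_\gamma(\cdot,\Sigma)$ for a closed submanifold $\Sigma\subset\partial X$ of positive codimension.
\end{itemize}
\end{proposition}

\begin{proof}
(i) On the cylinder, $\sup|h|/S$ is non-increasing in $t$ and tends to zero as $t\to-\infty$. On $\Bry\times\R^q$, the ratio $|h|/S$ tends to zero with the distance from the tips, uniformly in time. After translating in time and in $\R^q$ and passing to a limit, we may assume that its supremum is attained. By the strong maximum principle the ratio is constant at earlier times, so it is zero.

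(ii) This is the maximum principle.

(iii) If $\alpha=1$, then $h$ is a bounded solution of the Euclidean heat equation whose initial data vanish almost everywhere. Let $\alpha<1$. On $G_\alpha$ the function $v=S+|\nabla f|^2+k/2$ satisfies $v\asymp1+A^2$, $\Delta_fv=v$ and $|\nabla v|^2\le v$. So $(\Delta_f+2\mu)v^{-1/2}\le-\frac14v^{-1/2}$ outside a compact set. By \eqref{AC}, $(\Delta_f+2\mu)S\le-S$.

For small $c>0$, the function $\Psi=S+cv^{-1/2}$ therefore satisfies $(\Delta_f+2\mu)\Psi\le-\frac14\Psi$ everywhere. Thus $t^{-1/4}\Psi\circ\phi_t$ is a supersolution along the flow. Since $|h|\le C\Psi\circ\phi_t$, comparison from time $t_0$ gives $|h(t)|\le C(t_0/t)^{1/4}\Psi\circ\phi_t$. Let $t_0\to0$.

(iv) Take points tending to infinity along which $A$ stays bounded. The flow based at them converges to the static Euclidean flow, and $h$ subconverges to a solution as in (iii) with $\alpha=1$. Hence $h\to0$ at infinity, and nondegeneracy applies.
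\end{proof}

\section{Handles of codimension at least three}\label{s4}

Let $\Sigma\cong S^{q-1}\subset\partial X$ be the attaching sphere, with induced metric $\gamma_\Sigma$. The main parameter is $\eps_0\to0$. Unless we say otherwise, constants are independent of all parameters. Subsections \ref{base} and \ref{glue} also serve for $k=2$.

\subsection{The base of the handle}\label{base}
Extend the metric $dx^2+\gamma_\Sigma$ from the collar $\Sigma\times[-1,1]$ to a disc $D^q$ with boundary $\{x=1\}$. Let $(B,g_0)$ be the cone over this disc. Fix a positive function $\beta_0$ on $\R$ with $\beta_0'>0$, equal to $x$ for $x\ge2$ and to $1/|x|$ for $x\le-2$.

Given $\delta\ll x_0\le\eps_0$, put $\beta=\delta\beta_0(x/\delta)$ on the collar. Extend $\beta$ over the disc as $\delta^2$ times a fixed positive function. We use only the part $x\le x_0$ of $B$. Define
\[
T=\tfrac14\eps_0r^2\beta^2,\qquad \kappa=|\nabla T|,\qquad \Lambda=T/\kappa,\qquad
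\eps=\kappa^2/T=\eps_0(\beta^2+|\nabla\beta|^2).
\]
Then $\Lambda\asymp r(|x|+\delta)$ on the collar and $\Lambda\asymp r$ elsewhere. The injectivity radius is at least $c\Lambda$, and
\begin{equation}\label{symb}
|\nabla^jT|\le C_jT\Lambda^{-j},\qquad|\nabla^j\Rm(g_0)|\le C_j\Lambda^{-2-j},\qquad\eps\le C\eps_0 .
\end{equation}
Let $N$ be the vector field equal to $\nabla T/\kappa^2$ off $\{x>2\delta\}$ and to $\partial_x/\partial_xT$ on $\{x\ge4\delta\}$, interpolated by a cutoff in $x/\delta$. Then $NT=1$ and $\kappa N-\nabla T/\kappa=O(\eps)$, each derivative costing a factor $\Lambda^{-1}$.

The spacetime of the handle is $\{(b',t):0<t<T(b')\}\times S^{k-1}$, completed by an \emph{axis} over $\{t=T\}$. Near the axis we use coordinates $(b,z)\in B\times\R^k$, $|z|\le\eps(b)^{-1/2}$. Here $t=T(b)$, the point of $S^{k-1}$ is $z/|z|$, and $b'$ is the point on the $N$-orbit of $b$ with
\[
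T(b')=T(b)+\kappa(b)^2|z| .
\]
Dilations act on $b$ and fix $z$.

All of this makes sense for $q=0$ as well, with $B=(0,\infty)$ and $T=\eps_0x^2/4$. We call this the \emph{$k$-dimensional model}.

\subsection{The metric on the handle}
Let $p=k-1\ge2$, and let $g_\circ$ be the round metric on $S^p$ with $\Ric=\frac12g_\circ$. The Ricci flow for $g_B+Ug_\circ$ reads
\begin{equation}\label{warp}
\begin{aligned}
\partial_tU&=-1+\Delta U+\frac{p-2}2\frac{|\nabla U|^2}U,\\
\partial_tg_B&=-2\Ric(g_B)+p\,\frac{\nabla^2U}U-\frac p2\,\frac{dU\otimes dU}{U^2}.
\end{aligned}
\end{equation}
Put $\sigma=T-t$ and $s=\sigma/\kappa^2\le1/\eps$. For $s$ large, the \emph{outer data} are $\partial=\partial_t$ and
\begin{equation}\label{outer}
\begin{aligned}
U&=\sigma-\sigma\Delta T-\tfrac{p-2}2\kappa^2\log s,\\
g_B&=g_0-2t\Ric(g_0)+p\log(T/\sigma)\nabla^2T-\tfrac p2(\sigma^{-1}-T^{-1})\,dT\otimes dT .
\end{aligned}
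\end{equation}
Derivatives of $T$ refer to $g_0$. These data are self-similar, and at $t=0$ they define a cone metric.

In the next computation $O(\cdot)$ includes derivatives: each spatial derivative costs $\kappa/\sigma\geq\Lambda^{-1}$ and each time derivative costs $1/\sigma$. Let $\eta=s^{-1}\log s+\eps\log(1/\eps)$. By \eqref{symb} we have $\nabla^2T=O(\eps)$ and $t\Ric(g_0)=O(\eps)$. Hence $U=\sigma(1+O(\eta))$ and $g_B=g_0+O(\eta)$. It follows that
\[
\nabla U=\nabla T+O(\eta\kappa),\quad \nabla^2_{g_B}U=\nabla^2T+O(\eta/s),\quad
\Ric(g_B)=\Ric(g_0)+O\big(\eta/(s\sigma)\big).
\]
The time derivatives of \eqref{outer} are exactly the right-hand sides of \eqref{warp} evaluated at $(g_0,\sigma)$. Therefore
\begin{equation}\label{outerr}
E=O\big(\eta/(s\sigma)\big).
\end{equation}

Next, write $\Bry$ away from its tip in a coordinate $s$ with $\nabla u=\partial_s$. It takes the form $(1-S)ds^2+U(s)g_\circ$, and its flow is obtained by replacing $s$ with $s-t$. The expansion recalled in Section \ref{s3} gives $S=p/(2U)+O(U^{-2})$ and $\Delta U=O(U^{-2})$, where $\Delta$ is the Laplacian of the radial metric. By \eqref{warp}, $U'=1-(p-2)/(2U)+O(U^{-2})$. After a translation of $s$, we obtain
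\begin{equation}\label{bry}
g_\Bry=\Big(1-\frac p{2s}\Big)ds^2+\Big(s-\frac{p-2}2\log s\Big)g_\circ+O(s^{-2}\log s),
\end{equation}
with derivatives. Identify $\Bry$ equivariantly with $\R^k$ so that $|z|=s$ for large $s$. The \emph{inner data} are
\[
g=g_0|_{\{T=t\}}+\kappa(b)^2g_\Bry,\qquad\partial=N-\kappa(b)^{-2}\nabla u ,
\]
where $N$ acts on $b$ and $\nabla u$ on $z$. We pass from the inner to the outer data by a cutoff in $|z|/s_1$, on $s_1\le|z|\le2s_1$. The number $s_1$ is chosen below.

With $A$ the radius of the spheres, put $\chi=\varrho^2$ and
\begin{equation}\label{weights}
\Theta=\frac t{A^2+\eps t},\qquad\varrho^2=\frac t{1+\Theta},\qquad\psi=\eps^{3/2}\,\Theta^{1/2}(1+\Theta).
\end{equation}
On the handle this means
\[
\varrho^2\asymp\kappa^2(1+s)\,t/T,\qquad\psi\asymp(1+s)^{-3/2}(t/T)^{1/2}.
\]
We use \eqref{weights} on $G_\alpha$ too, with $\eps=\alpha^2$.

We say that a sequence of points $P_i$ has a \emph{good limit} if the following holds along a subsequence. The flows, rescaled by $\varrho(P_i)^{-2}$, converge smoothly to one of the flows in Proposition \ref{van}, up to scaling and translation in time. The functions $\varrho/\varrho(P_i)$ and $\psi/\psi(P_i)$ stay locally bounded above and below. In the limit, $\psi/\psi(P_i)$ satisfies the bound imposed there on $|h|$. In case (iv) we also require that the triples converge, with $P_i$ in a compact set.

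If every sequence has a good limit and $\psi$ is bounded, then the uniform bounds in (H1) hold. So does (H3): otherwise, rescaling at points where $|h_i|\ge c\psi_i$ produces a nonzero solution, against Proposition \ref{van}.

\begin{lemma}\label{handle}
One can choose $s_1=s_1(\eps_0)$ so that, on the handle and on the $k$-dimensional model, (H2) holds and every sequence of points has a good limit as $\eps_0\to0$.
\end{lemma}

\begin{proof}
In the outer region, \eqref{outerr} gives
\[
\varrho^2|E|/\psi\le C\eta s^{1/2}\le C\big(s_1^{-1/2}\log s_1+\eps^{1/2}\log(1/\eps)\big).
\]
The same bound holds for derivatives at scale $\varrho$.

Now fix $s_1$, and rescale by $\kappa^{-2}$ at a point of the axis. Since $\kappa/\Lambda=\eps\to0$, the base converges to Euclidean space. The function $T$ converges to a linear function of unit gradient, and $N$ converges to that gradient. So the inner data converge to $\Bry\times\R^q$ with time field $\partial_t-\nabla u$. The outer data converge to the product of $\R^q$ with the explicit metric in \eqref{bry}, with the same time field.

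By \eqref{bry}, the limiting interpolation has $\varrho^2E=O(s^{-2}\log s)=O(s_1^{-1/2}\log s_1)\,\psi$. Thus (H2) holds if $s_1\to\infty$ slowly enough.

Consider a sequence of points. If $s$ is bounded, the limit is $\Bry\times\R^q$. If $s\to\infty$, the scale $\sqrt\sigma$ is much smaller than the distance $\sigma/\kappa$ over which $\sigma$ varies. The limit is then an ancient cylinder if $t/T\to1$. In both cases the weight is comparable to $S^{3/2}$. If $t/T$ has a limit in $[0,1)$, we get a cylinder or a flat space on a finite time interval, with weight at most $C\sqrt t$.
\end{proof}

\subsection{A path of \texorpdfstring{$k$}{k}-dimensional triples}\label{path}
The $k$-dimensional model is a conical triple $\widehat G$ on $\R^k$. By \eqref{outer}, its cone is that of $G_{\alpha(\eps_0)}$, where $\alpha$ is continuous and $\alpha(\eps_0)^2\sim(p-1)\eps_0/2$. Choose the coordinate $y\in\R^k$ so that $|y|$ is the radius function of this cone near infinity.

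By Lemma \ref{handle} and Proposition \ref{pert}, for small $\eps_0$ there is an $O(k)$-invariant conical expander $\widehat G+h$, with $\|h\|_j\to0$. It is positively curved at the origin, so it equals $\Phi^*G_{\alpha(\eps_0)}$ for a radial diffeomorphism $\Phi$. All small $\alpha$ arise in this way. Consequently, sequences of points in the $G_\alpha$ have good limits as $\alpha\to0$. For $\alpha$ bounded below they have good limits of type (ii) or (iii).

We join the flat triple $G_1$ to $\widehat G$ by a continuous path $(G^\tau,W^\tau)$, $0\le\tau\le1$, in three segments.
\begin{enumerate}
\item Run through the $G_\alpha$, from $\alpha=1$ to $\alpha(\eps_0)$.
\item Pull back by $(1-c)\,\mathrm{id}+c\,\Phi$, with $c$ going from $0$ to $1$.
\item Pass to $(\widehat G+ch,\widehat W-V(ch))$, with $c$ going from $1$ to $0$.
\end{enumerate}
For fixed $\eps_0$, the constants in \eqref{cone} are uniform along the path. The cones are $dy^2+(\alpha_\tau^{-2}-1)\,d|y|^2$, with $\alpha_\tau<1$ for $\tau>0$. Each member carries the functions \eqref{weights}, which we denote by $\varrho^\tau,\psi^\tau$; on the last two segments we take $\eps=\alpha(\eps_0)^2$. As $\eps_0\to0$, any sequence of members satisfies (H2), and any sequence of points in their products with $\R^q$ has a good limit.

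\subsection{Gluing}\label{glue}
Use the normal exponential map and the framing of the handle to identify a neighbourhood of $\Sigma$ with part of $\Sigma\times\R^k$. Then $\gamma=\gamma_\Sigma+dy^2+O(|y|)$. For $\theta>0$, let $G^\tau(\theta)$ be $\theta$ times the pull-back of $G^\tau$ under $y\mapsto y/\sqrt\theta$. Let $\xi^\tau(\theta)$ be $\theta^{-1}$ times the pull-back of $W^\tau+\frac12y\partial_y$. Put $d=(|y|^2+\theta)^{1/2}$.

Fix a cutoff $\zeta$ equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$. Take a partition $0=\tau_0<\dots<\tau_n=1$ and scales $a_1\gg a_*\gg a_2\gg\dots\gg a_{n+1}$. Define
\begin{align*}
\gamma(\theta)&=\gamma+\zeta(d/a_*)(\gamma_\Sigma+dy^2-\gamma)+\sum_{j=1}^n\zeta(d/a_j)\big(G^{\tau_j}(\theta)-G^{\tau_{j-1}}(\theta)\big),\\
\xi(\theta)&=\sum_{j=1}^n\zeta(d/a_j)\big(\xi^{\tau_j}(\theta)-\xi^{\tau_{j-1}}(\theta)\big).
\end{align*}
This gives the self-similar data
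\begin{equation}\label{link}
g=dr^2+r^2\gamma(t/r^2),\qquad\partial=\partial_t+r^{-2}\xi(t/r^2).
\end{equation}
Choose $r_1$ with $1\ll r_1\ll1/a_1$. At $t=1$, on $r_1\le r\le2r_1$, these data are just the cone. There we interpolate between them and the given expander, which we keep on $r\le r_1$.

For $d\le a_n$ we have $\gamma(\theta)=\gamma_\Sigma+\widehat G(\theta)$. There, our spacetime is the product of $\{r>0\}\times\Sigma$ with that of the $k$-dimensional model, at time $\theta=t/r^2$. By the choice of $N$, the same is true of the part $x\ge4\delta$ of the spacetime of the handle, with the same smooth structure. On this common part $d\asymp x$, with constants depending on $\eps_0$. We take $\delta\ll a_{n+1}\ll x_0$ and switch from \eqref{link} to the data of the handle by the cutoff $\zeta(d/a_{n+1})$.

The result is a conical triple on $X'$. Indeed, in the compactification by $1/r$ we have removed from $X$ a half-tube $|y|^2+r^{-2}<\mathrm{const}$ around $\Sigma$. In its place we have attached the slice $t=1$ of the handle. This slice is $D^q\times\R^k$, because each ray of $B$ meets $\{T=1\}$ once. The attaching map respects the framing. All pieces are cone metrics at $t=0$ and satisfy \eqref{cone}.

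We define $\varrho$ and $\psi$ by combining the functions $\varrho^{\tau_j}(ry)$, $\psi^{\tau_j}(ry)$ and those of the handle, with the same cutoffs. In the unmodified region we use $\varrho^0$ and $\psi^0$, evaluated at a radius $A$. Here $A/r$ is a fixed function on $\partial X$, equal to $|y|$ near $\Sigma$ and smooth and positive elsewhere. Over the compact part of $M$ we extend $\varrho$ and $\psi$ as fixed positive functions.

Fix $\eps_0$. Let $r_1\to\infty$, and let $r_1a_1$, the mesh of the partition and $\delta/a_{n+1}$ tend to zero. Consider a sequence of points outside the part $x\le\sqrt{\delta a_{n+1}}$ of the handle, which Lemma \ref{handle} already covers. Along a subsequence, one of three things happens.
\begin{enumerate}
\item[(1)] The points stay in a compact subset of $M$, where the triple is the given expander.
\item[(2)] $A\to\infty$. Each piece then differs from a cone by $O(A^{-2})$, and at most one cutoff in $d$ is active, at scale $A$. So the flow converges to the static Euclidean flow, and $E=O(A^{-2})$ with all derivatives. Since $\psi\asymp A^{-1}$, we have $E=o(\psi)$. The constants here depend only on $\eps_0$.
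\item[(3)] $r\to\infty$ and $A$ is bounded. In the coordinate $ry$, the cone over $\Sigma$ becomes flat and the jumps between consecutive $G^{\tau_j}$ tend to zero. So the flow, the error and the weights converge smoothly to those of $(G^\tau,W^\tau)\times\R^q$ for some $\tau$. This includes the last junction, with $\tau=1$: as $x\to0$, the rescaled data $(g_0,T,N)$ converge to those of the $k$-dimensional model times $\R^q$.
\end{enumerate}
For each $\eps_0$ we take the parameters so far along that these descriptions hold within $\eps_0$, in $C^{[1/\eps_0]}$, on rescaled regions of size $1/\eps_0$. In (2) and (3) the error is measured relative to $\psi/\chi$.

\begin{proof}[Proof of Theorem \ref{C} for $k\ge3$]
Let $\eps_0\to0$. By Lemma \ref{handle}, Subsection \ref{path} and (1)--(3), the glued triples satisfy (H2), and every sequence of points has a good limit. They are therefore admissible, and Proposition \ref{pert} gives the expanders.

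The corrections do not change the limits. In a limit of type (i) the scalar curvature is positive. In the other limits $\varrho$ is bounded below, and the limit either has $S\ge0$ or is the given expander. Since $\inf S_g\le0$, this proves the bound on $\inf S_{g_i}$.

Suppose that the given cone has positive scalar curvature, that is, $S_\gamma>(m-1)(m-2)$. We choose $a_1$, then $\tau_1$, then $a_*$, and then the rest of the partition, so as to keep this inequality on the new link.
\begin{itemize}
\item On $a_1\le|y|\le2a_1$ it persists if $\tau_1$ is small.
\item On $2a_*\le|y|\le a_1$ the link is $\gamma+(\alpha^{-2}-1)d|y|^2$, with $\alpha=\alpha_{\tau_1}$. Its scalar curvature is $\alpha^2S_\gamma+(1-\alpha^2)S'$, where $S'$ is the scalar curvature of the tube $\{|y|=\mathrm{const}\}$. As $k\ge3$, $S'$ is large.
\item For smaller $|y|$, down to and including the last junction, the link rescaled by $|y|^{-2}$ is arbitrarily close to the product of $\R^{q-1}$ with a cone of some $G_\alpha$. Here $\alpha\le\max_{\tau\ge\tau_1}\alpha_\tau<1$. So the scalar curvature is at least $c|y|^{-2}$.
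\item On the handle, the cone has scalar curvature $(p/2+o(1))/T>0$.
\end{itemize}
Lemma \ref{pos} now gives $S_{g_i}>0$.
\end{proof}

\section{Handles of codimension two}\label{s5}

For $k=2$ the front is the cigar:
\[
g_c=ds^2+a^2d\vartheta^2,\quad a=2\tanh(s/2),\quad u=2\log\cosh(s/2),\quad S_c=e^{-u}.
\]
Here $s=|z|$, $\Ric=\Hess u$, and $\Delta_c:=\Delta+\nabla_{\nabla u}$ satisfies $\Delta_cu=1$. Its asymptotic cylinder is $g_{cyl}=ds^2+4d\vartheta^2$. This cylinder does not shrink, and the weight of Section \ref{s4} is no longer available. We use instead a more accurate approximate solution and an explicit barrier, with $\chi=1$.

Let $L_c=\Delta_c+2\mathring R$, acting on $O(2)$-invariant symmetric tensors on $(\R^2,g_c)\times\R^q$ that are constant along $\R^q$. Such a tensor \emph{decays} if it is $O(e^{-cs})$, with all derivatives, for every $c<1$. Let $I(F)$ be the integral over the cigar of the trace of $F$ in the two cigar directions.

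\begin{lemma}\label{cigar}
If $F$ decays and $I(F)=0$, then $L_ch=F$ has a decaying solution, depending linearly and continuously on $F$.
\end{lemma}

\begin{proof}
On the multiples $F=F_0g_c$ of the cigar metric, $L_c=\Delta_c+S_c$. Put $h=S_cwg_c$. The equation becomes $(aS_cw')'=aF_0$. Since $I(F)=0$, we may take $w(0)=0$ and
\[
aS_cw'=\int_0^saF_0=-\int_s^\infty aF_0 .
\]
Then $h$ decays. On the orthogonal complement of these multiples $\mathring R\le0$, and $\Delta_ce^{-cu}\le-c(1-c)e^{-cu}$. The solution is obtained by exhaustion.
\end{proof}

Keep the notation of Subsection \ref{base}. A function or tensor on $B$ is a \emph{symbol of order $j$} if it is dilation invariant and $O(\eps^j)$, each derivative costing $\Lambda^{-1}$. Let $\mathcal S^j$ be the class of dilation invariant, $O(2)$-invariant tensors in the chart $(b,z)$ which, in units of $\kappa$, satisfy
\[
|(\Lambda\nabla_b)^l\nabla_z^iF|\le C_{c,l,i}\,\eps^je^{-cs}\qquad\text{for all }c<1.
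\]
In these units, $N$ and the tangential derivatives map $\mathcal S^j$ to $\mathcal S^{j+1}$.

\begin{lemma}\label{approx}
The spacetime of the handle carries self-similar data with
\[
|\nabla^jE|\le C_j\eps^4\kappa^{-2-j},
\]
and likewise for time derivatives. At $t=0$ the metric is the cone $g_0+\ell^2d\vartheta^2$, where $\ell/(2\kappa)-1$ is a symbol of order $1$. Moreover
\begin{equation}\label{curv}
\Rm=\kappa^{-2}\Rm(g_c)+\mathcal R,\qquad|\mathcal R|\le C(e^{-s/2}+\eps)/T,
\end{equation}
with corresponding bounds on derivatives. The components $\mathcal R_{\tan}$ of $\mathcal R$ tangent to $\{z=\mathrm{const}\}$ are $o(1/T)$.
\end{lemma}

\begin{proof}
Given such an $\ell$, let $g^{out}$ be the Taylor polynomial of degree three in $t$ of the formal Ricci flow starting from $g_0+\ell^2d\vartheta^2$. Each time derivative costs $\Lambda^{-2}$, and $t\Lambda^{-2}\le\eps$. So $g^{out}$ has curvature $O(\eps/T)$ and error $E^{out}=O(\eps^4/T)$, with $\partial=\partial_t$. In the chart, up to relative errors $O(\eps(1+s))$, the metric $g^{out}$ equals $g_0|_{\{T=t\}}+\kappa^2g_{cyl}$ and $\partial_t$ equals $N-\kappa^{-2}\partial_s$.

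Let $\hat\zeta(s)$ vanish for $s\le1$ and equal $1$ for $s\ge2$. Set
\begin{align*}
g&=g_0|_{\{T=t\}}+\kappa^2g_c+\hat\zeta\big(g^{out}-g_0|_{\{T=t\}}-\kappa^2g_{cyl}\big),\\
\partial&=N-\kappa^{-2}\nabla u+\hat\zeta\big(\partial_t-N+\kappa^{-2}\partial_s\big).
\end{align*}
For $s\ge2$ these differ from the outer data by $O(e^{-s})$. We cut off the difference, and all later corrections, at $s\asymp\eps^{-1/2}$. The resulting errors lie in every $\mathcal S^j$.

Let $F=\kappa^2(E-\hat\zeta E^{out})$. For $s\geq2$ every term of $F$ contains a decaying factor. The terms of order zero in $\eps$ cancel, because the cigar and the cylinder are steady solitons. Starting from $\ell=2\kappa$, we thus have $F\in\mathcal S^1$.

Suppose $F\in\mathcal S^j$. There are two ways to change it.
\begin{itemize}
\item Adding $h\in\mathcal S^j$ to $g$, and $-V(h)$ to $\partial$, changes $F$ by $-L_ch$ modulo $\mathcal S^{j+1}$. This follows from \eqref{dT}.
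\item Multiplying $\ell$ by $1+e$, with $e$ a symbol of order $j$, changes $F$ by $eF_*$ modulo $\mathcal S^{j+1}$. Here $F_*$ is the derivative at $e=0$ of $2\Ric-\Lie_{\nabla u}g$ for the surface metric $g_c+4\hat\zeta((1+e)^2-1)d\vartheta^2$. It decays.
\end{itemize}
By Gauss--Bonnet and the divergence theorem, the trace of $2\Ric-\Lie_{\nabla u}g$ on that surface has integral $8\pi-8\pi(1+e)$. So $I(F_*)=-8\pi$. We take $e=I(F)/8\pi$ and apply Lemma \ref{cigar} to $F+eF_*$ at each point $b$. This improves $F$ to $\mathcal S^{j+1}$. Three such steps give the bound on $E$.

The decomposition \eqref{curv} follows from the construction, since $\eps\kappa^{-2}=1/T$. For bounded $s$, the submanifolds $\{z=\mathrm{const}\}$ of a time slice have intrinsic curvature $O(\Lambda^{-2})$ and second fundamental form $O(\Lambda^{-1})$. By the Gauss equation, $\mathcal R_{\tan}=O(\eps/T)$ there. For large $s$ we use \eqref{curv}.
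\end{proof}

We now construct the barrier. Choose a convex function $\hat s(s)$ which is constant for $s\le2$ and equals $s$ for large $s$, with $0\le\hat s'\le1$ and $\hat s''\le1$. For a function $H$ on $B$, let $\tilde H(b,z)$ be its value at the point of the $N$-orbit of $b$ where $T=T(b)+\kappa^2\hat s$. For large $s$ this is $H(b')$, so $\tilde H$ extends to the whole handle. If $|\nabla^jH|\le C_j\Lambda^{-j}$ for $j\ge1$, then
\begin{equation}\label{tilde}
(\partial-\Delta)\tilde H=N(H)(1-\Delta_c\hat s)+O(\eps^{1/2}/T).
\end{equation}
Here $1-\Delta_c\hat s=O(e^{-s})$, and $N(H)=O(1/T)$.

By the choice of $\beta$, there is a dilation invariant function $w\asymp\eps^2$ on $B$ with $N(w)\ge0$, such that $H=\log w$ satisfies these bounds. We take $w$ non-decreasing in $x$, constant off the collar, and equal to $\eps_0^2$ for $x\ge2\delta$. Define
\[
\Phi=\tfrac14(t/\tilde T)^{1/2},\qquad\Psi=tS+\Phi,\qquad\psi=\tilde w\Psi,\qquad\varrho^2=\eps t .
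\]

\begin{lemma}\label{barrier}
As $\eps_0\to0$, these data satisfy (H1) and (H2). Moreover $tS\ge-o(1)$ and
\[
(\partial-\Delta-2\mu)\psi\ge\frac\psi{3t}.
\]
\end{lemma}

\begin{proof}
Put $K=\kappa^{-2}S_c\asymp e^{-s}/(\eps T)$, and $K=0$ outside the chart. By \eqref{curv},
\begin{equation}\label{small}
|\mathcal R|\le C\eps^{1/2}(K+1/T)\le C\eps^{1/2}(K+\Phi/t).
\end{equation}
Hence $\Psi=(1+o(1))(tK+\Phi)$ and $tS\ge-C\eps^{1/2}$. In the same way $\nabla\Psi=t\nabla_zK+o(\Psi/\kappa)$, and $|\nabla^j\Psi|\le C_j\kappa^{-j}\Psi$. Since $c\,\eps^2(t/T)^{1/2}\le\psi\le C\eps$, conditions (H1) and (H2) follow from Lemma \ref{approx}.

Take an orthonormal frame with $e_1,e_2$ normal to $\{z=\mathrm{const}\}$, and let $K_{ab}$ be the sectional curvatures. Put $K'=\sum_{a>2}(K_{1a}+K_{2a})$ and $K''=\sum_{a,b>2}K_{ab}$. If $|\mathcal R|\ll K$, then $\mu$ is a simple eigenvalue, and first-order perturbation gives
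\begin{gather*}
\mu=K_{12}+O(|\mathcal R|^2/K),\qquad S=2K_{12}+2K'+K'',\\
|\Ric|^2=2K_{12}^2+2K_{12}K'+O(|\mathcal R|^2).
\end{gather*}
The terms in $K'$ cancel in the difference, so
\[
|\Ric|^2-\mu S=O(K|\mathcal R_{\tan}|+|\mathcal R|^2).
\]
This bound is trivial if $|\mathcal R|\ge cK$. By Lemma \ref{approx}, it gives $t(|\Ric|^2-\mu S)=o(\Psi/t)$.

Write $\mathcal D=\partial-\Delta-2\mu$. The error $E$ contributes $O(|\nabla^2E|+|\Rm||E|)$ to the evolution of $S$, which is negligible. Thus $\mathcal D(tS)=K+o(\Psi/t)$. From \eqref{tilde} with $H=\log T$, and from \eqref{small},
\[
\mathcal D\Phi=\frac\Phi{2t}-K\Phi+o(\Psi/t).
\]
As $\Phi\le\frac14$, we obtain $\mathcal D\Psi\ge(\frac12-o(1))\Psi/t$.

Finally, $\partial_sK=-Ku'$, and \eqref{tilde} with $H=\log w$ gives
\[
\tilde w^{-1}\mathcal D\psi=\mathcal D\Psi+tK\,N(\log w)\big[1-\hat s''+\hat s'(u'-a'/a)\big]+o(\Psi/t).
\]
The bracket is non-negative, because $u'=\tanh(s/2)\ge1/\sinh s=a'/a$ for $s\ge2$.
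\end{proof}

\begin{proof}[Proof of Theorem \ref{C} for $k=2$]
At $t=1$ the last inequality of Lemma \ref{barrier} reads $(\Delta_W+2\mu)\psi\le-\psi/3$. Suppose that a triple satisfies
\begin{equation}\label{gap}
(\Delta_W+2\mu+|E|)\psi\le-\psi/5
\end{equation}
outside a compact set $\Omega$. Near infinity $1+C\psi$ is a supersolution dominating $\psi$, with $C$ depending on the triple. So \eqref{kato} and the maximum principle give
\begin{equation}\label{mp}
\sup|h|/\psi\le5\sup|Lh|/\psi+\sup_\Omega|h|/\psi
\end{equation}
whenever $\|h\|_2<\infty$.

The two-dimensional model $\widehat G$ satisfies \eqref{gap} with $\Omega$ empty, so it is admissible. As in Subsection \ref{path}, we obtain $\widehat G+h$, isometric to some $G_\alpha$, and a path from $G_1$ to $\widehat G$. Since $\psi\le C\varrho^2$, the coefficients of \eqref{gap} change only by $o(1)$, relative to $\psi$, along the last segment. The weight of $\widehat G$ therefore remains a barrier there.

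On $G_\alpha$, let $\nu$ be the value of $S$ at the origin, and let $v=S+|\nabla f|^2+1$. Then $\Delta_fv=v$, $|\nabla v|^2\le v-1$, $2\mu=S$ and $S=\nu e^{1+\nu-v}$. Put
\[
\varrho^2=\frac1{1+\nu},\qquad\psi=\varrho^4\Big(S+\frac14\Big(\frac{1+\nu}v\Big)^{1/2}\Big).
\]
From $(\Delta_f+S)S=-S$ and $\frac34|\nabla v|^2v^{-2}\le\frac3{16}$ we get $(\Delta_f+2\mu)\psi\le-\frac5{16}\psi$.

Condition (H1) holds uniformly in $\alpha$. For the metrics, this follows from $0\le S\le\nu$, Shi's estimates and the injectivity radius estimate for open surfaces of positive curvature. For $\psi$, it follows from the formula for $S$. At the end of the first segment $1+\nu\asymp1/\eps_0$. There we interpolate linearly between the two choices of $\varrho$ and of $\psi$ on the same expander.

Every member of the path now satisfies (H1), (H2) and $S\ge-o(1)$. It satisfies \eqref{gap} with $\frac14$ in place of $\frac15$. Its weight is $c_\tau|y|^{-1}+O(|y|^{-2})$ at infinity, with derivatives.

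We glue as in Subsection \ref{glue}. Alternative (3) remains valid, because the construction in Lemma \ref{approx} depends continuously on $(g_0,T,N)$ and commutes with taking products with $\R^q$. In that case \eqref{gap} is inherited from the limit. In case (2) we have $W\psi/\psi\to\frac12$, while the other terms in \eqref{gap} are $o(\psi)$. So \eqref{gap} holds outside a fixed compact set $\Omega\subset M$.

Let $h_i$ be as in (H3). On $M$ they subconverge to a solution as in Proposition \ref{van}(iv), which is zero. Then \eqref{mp} gives (H3), and Proposition \ref{pert} provides the expanders.

The glued metrics have $S\ge\inf S_g-o(1)$, by Lemma \ref{barrier} and (1)--(3). The correction changes $S$ by at most $C\varrho^{-2}\psi\|h_i\|_2=o(1)$.
\end{proof}

\section{Geometric applications}\label{s6}

\begin{proof}[Proof of Theorem \ref{B}]
Put a copy of the $m$-dimensional expander $G_{1/2}$ on each $0$-handle. It is nondegenerate by \eqref{decay} and Proposition \ref{van}(iii). Both it and its cone have positive scalar curvature. Now attach the remaining handles one at a time, using Theorem \ref{C}.
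\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Clearly (c) implies (a).

Assume (a). Let $Y$ be a component of $\partial X$, and let $\widehat X$ be the cover of $X$ corresponding to the image of $\pi_1(Y)$. Then $Y$ lifts to a compact boundary component of $\widehat X$. If (b) fails, $\widehat X$ is non-compact or has another boundary component. In both cases its interior has at least two ends. But the lifted expander has $S>(m-1)\lambda$, contradicting the theorem of Munteanu and Wang quoted in the introduction.

Assume (b), so that $(X,\partial X)$ is $1$-connected. By Wall's theorem \cite{Wa}, if $(X,\partial X)$ is $j$-connected with $j\le m-4$, then $X$ is built from $\partial X$ with handles of index greater than $j$. Turning this decomposition upside down, we see that for $m\ge5$ the manifold $X$ has only handles of index at most $m-2$. For $m=3$, the loop theorem and the Poincar\'e conjecture show that $X$ is a handlebody. Theorem \ref{B} gives (c).
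\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
(i) An oriented $3$-manifold bounds a manifold with only $0$- and $2$-handles \cite{Li}. In higher dimensions, surgery makes the null-cobordism simply connected, and Theorem \ref{A} applies.

(ii) As in \cite{GL}, surgery on a null-cobordism $X$ kills $\pi_1(X)$ and the kernel of $w_2$ on $\pi_2(X)$. In both cases $(X,Y)$ becomes $2$-connected. Apply Wall's theorem and Theorem \ref{B}(\textbf I).

(iii) Use $1$- and $2$-handles corresponding to a presentation.

(iv) Exhaust the manifold by compact sets $X_1\subset X_2\subset\cdots$, each obtained from the previous one by attaching a collar and at most one handle. Fix a point $o\in X_1$. Inductively, construct nondegenerate conical expanders $(g_j,f_j)$ on $X_j$, as in the proof of Theorem \ref{B}.

Let $K_j$ be a compact subset of the interior of $X_j$ containing $X_{j-1}$ and the $g_j$-ball $B(o,j)$. The surgery takes place outside any given compact set. So we may arrange that $(g_{j+1},f_{j+1})$ is as close to $(g_j,f_j)$ on $K_j$ as we like, and that $\inf S$ drops by less than $2^{-j-1}\delta$. The sequence then converges to a soliton $(g,f)$ with $g\ge g_j/2$ on $K_j$. Hence $g$ is complete, and $S>-\delta$.

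If all indices are at most $m-3$, then $S\ge0$ in the limit. We may keep $S(o)>0$, and the strong maximum principle gives $S>0$.
\end{proof}

\end{document}
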